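# Superexponential decay of diffusions in steady incompressible flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the decay of solutions of the advection–diffusion equation when the velocity is divergence free, does not depend on time, and has a bounded stream matrix. We show that in dimension $d\ge3$ a nonzero solution can decay like $\exp(-t^\alpha)$, for every $\alpha>d/(d-2)$. For $d\geq 4$ this occurs in every bounded domain and on the torus. The exponent is sharp: a solution which decays faster than every exponential is $O(\exp(-ct^{d/(d-2)}))$ if $d\ge3$, and is zero if $d\le 2$. It follows that the root functions of the generator need not be complete. Our solutions live in a thin tube of infinite length, in which the equation reduces exactly to an equation on the line.

## 1. Introduction

This paper deals with the long time behavior of solutions of

$$\partial_tu=\operatorname{div}(A(x)\nabla u)\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega, \tag{1.1}$$

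where $\Omega\subset\mathbb R^d$ is bounded and $A$ is bounded, uniformly elliptic and independent of time. We are mainly interested in $A=I+K$ with $K$ real and skew-symmetric. Then (1.1) is the advection–diffusion equation

$$\partial_tu=\Delta u+b\cdot\nabla u,\qquad b_j=\sum_i\partial_iK_{ij},\qquad \operatorname{div}b=0, \tag{1.2}$$

for a steady incompressible flow with stream matrix $K$. The velocity $b$ is in general a distribution. Bounded stream matrices form a scale invariant class in which (1.2) still generates a diffusion with Gaussian bounds and Hölder continuous solutions [15, 19]. A solution *decays superexponentially* if $e^{\sigma t}\|u(t)\|_{L^2}\to0$ for every $\sigma$. We ask whether a nonzero solution can do so, and at which rates.

Let us first recall what is known. Lower bounds for evolution equations go back to Lax [9] and to Agmon and Nirenberg [2]. For bounded incompressible flows that depend on time, Miles and Doering [10] obtained a double exponential lower bound, and Rowan [17] constructed flows which attain it. Related examples and estimates are in [7, 8]. These examples use the time dependence to pass the solution from one Fourier mode to the next.

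If the coefficients do not depend on time, superexponential decay is tied to the completeness of the root functions (generalized eigenfunctions) of the adjoint operator. It is excluded for symmetric $A$ by the spectral theorem, and for bounded steady velocities by the theorem of Keldysh [5]. More generally, completeness holds if the numerical range lies in a sector of half-angle less than $\pi/d$; see Agmon [1] and, for nonsmooth problems, Agranovich [3]. For (1.2) this covers all bounded $K$ when $d=2$, but only $\|K\|_\infty<\tan(\pi/d)$ when $d\ge 3$. To our knowledge, for larger $K$ it was not known whether superexponential decay is possible, nor whether the root functions are complete. The same applies to general real nonsymmetric $A$.

We answer both questions and find the sharp exponent. For $d\ge3$ and every $\alpha>d/(d-2)$ we construct a bounded $K$ and a solution of (1.2) such that

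$$\exp(-Ct^\alpha)\le\|u(t)\|_{L^2}\le\exp(-ct^\alpha)\qquad\text{for all large }t. \tag{1.3}$$

For $d\ge4$ the domain is arbitrary. For $d=3$ it is a particular nonsmooth domain. No exponent strictly between $1$ and $d/(d-2)$ can occur, for any elliptic $A$.

In Section 2 we treat an equation on the line with a growing potential and a drift that carries mass in from infinity. It is an anharmonic oscillator conjugated by an exponential weight, an operator of the kind studied in [12]. We obtain a solution with the decay (1.3) from a contour integral (Theorem 2.3), in the spirit of Tychonoff's example [21].

In Section 3 we realize this equation exactly in a thin tube (Theorem 3.3). The potential comes from the cross-section, and the drift from a bounded skew-symmetric coefficient. The tube has infinite length and is coiled into a ball, as was done for another purpose by Simon [20]. For $d\ge4$ we remove its wall by means of a compactly supported transversal eigenfunction. The construction of that function follows Pliś [16], Miller [11] and Filonov [4].

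In Section 4 we change variables so that the symmetric part of $A$ becomes the identity. We use Nash's corrugations [14] under a volume constraint, as in Müller and Šverák [13], together with the Baire category method [6]. This gives the main result (Theorem 4.3) and the incompleteness of the root functions (Theorem 4.4).

In Section 5 we prove that the exponent is sharp (Theorem 5.2), by a variant of the classical determinant estimates. We also show that boundedness of $K$ cannot be replaced by continuity (Theorem 5.3).

Throughout, a matrix field $A$ is *elliptic* if it is bounded and measurable and $\operatorname{Re}A\xi\cdot\bar\xi\ge\nu|\xi|^2$ for some $\nu>0$. Let $L_A$ be the operator in $L^2(\Omega)$ associated with the form $\int A\nabla u\cdot\nabla\bar\phi$ on $H^1_0(\Omega)$. It is m-sectorial, and a *solution* is a function $u(t)=e^{-tL_A}f$ with $f\in L^2(\Omega)$. Its $L^2$ norm $\|u(t)\|$ is nonincreasing. A field is *piecewise continuous* if it is continuous on an open subset of full measure. We write $\mathbb T=\mathbb R/2\pi\mathbb Z$, $\langle s\rangle=(1+s^2)^{1/2}$ and $a\otimes n=an^T$. The positive constants $c,C$ may change from line to line.

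## 2. The case of the line

Fix $\beta\in(0,1)$ and put

$$W(s)=\langle s\rangle^{2\beta},\qquad \rho=\frac{1+\beta}{2\beta},\qquad \alpha=\frac{1+\beta}{1-\beta}=\frac{\rho}{\rho-1}. \tag{2.1}$$

Since $\rho>1$, we can choose $\omega\in(0,\pi/2)$ with $\pi/2<\rho\omega<\pi$. Let $\gamma=\cos\omega$ and $\Sigma=\{\lambda:|\arg\lambda|\le\omega\}$. Let $\Gamma$ be the boundary of $\Sigma$, oriented upward. For $R>0$, let $\Gamma_R$ be obtained from $\Gamma$ by replacing its part in $\{|\lambda|<R\}$ with the arc $\Sigma\cap\{|\lambda|=R\}$.

Let $\varphi_\lambda$ be the solution of

$$\varphi''=(W-\lambda)\varphi,\qquad\varphi(0)=1,\qquad\varphi'(0)=0.$$

It is even in $s$ and entire in $\lambda$.

**Lemma 2.1.** *There are $c_0,C_0>0$ such that for $\lambda\in\Sigma$ and $s\in\mathbb R$,*

$$|\varphi_\lambda(s)|+|\varphi_\lambda'(s)|\le C_0\exp\Big(\frac{|s|^{1+\beta}}{1+\beta}+C_0|s|-c_0|\lambda||s|^{1-\beta}+C_0|\lambda|^\rho\Big).$$

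*Proof.* Let $s\ge0$. Put $q=(1+|W-\lambda|^2)^{1/4}$ and $E=q|\varphi_\lambda|^2+q^{-1}|\varphi_\lambda'|^2$. Since $|W-\lambda|\le q^2$, we have $E'\le(|q'|/q+2q)E$.

On $[0,s]$ the function $q$ has at most two intervals of monotonicity, and $1\le q\le Q:=C(1+s+|\lambda|)$. Hence $\int_0^s|q'|/q\le2\log Q$. As $E(0)\le Q$, we obtain

$$|\varphi_\lambda(s)|+|\varphi_\lambda'(s)|\le2Q^2\exp\int_0^sq(x)\,dx .$$

Because $0\le W(x)-x^{2\beta}\le1$, we also have $q(x)\le2+|x^{2\beta}-\lambda|^{1/2}$.

Let $x_\lambda=(|\lambda|/\gamma)^{1/(2\beta)}$. If $x\ge x_\lambda$ and $p=x^{2\beta}$, then

$$|p-\lambda|^2\le p^2-2\gamma p|\lambda|+|\lambda|^2\le p^2(1-\gamma|\lambda|/p).$$

Thus $|x^{2\beta}-\lambda|^{1/2}\le x^\beta-\frac\gamma4|\lambda|x^{-\beta}$ for $x\ge x_\lambda$. For $0<x<x_\lambda$ the same inequality holds if we add $|\lambda|^{1/2}+\frac\gamma4|\lambda|x^{-\beta}$ to its right-hand side. The integral of this additional term over $(0,x_\lambda)$ is $C|\lambda|^\rho$. Integrating over $(0,s)$ gives the assertion. ∎

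Fix $\tau>0$ with $\tau\cos(\rho\omega)+C_0\le-1$, and define

$$g(t,s)=\frac1{2\pi i}\int_\Gamma e^{\tau\lambda^\rho-\lambda t}\varphi_\lambda(s)\,d\lambda,\qquad t\ge0,\ s\in\mathbb R. \tag{2.2}$$

By Lemma 2.1 the integral converges and may be differentiated. The function $g$ is real and satisfies $g_t=g_{ss}-Wg$. The next lemma shows that it grows in $s$ strictly more slowly than the functions $\varphi_\lambda$ can.

**Lemma 2.2.** *There is $c_1>0$ such that*

$$|g|+|g_s|+|g_t|\le C\exp\Big(\Big(\frac1{1+\beta}-c_1\Big)|s|^{1+\beta}+C|s|-c_1t^\alpha\Big).$$

*Proof.* By Cauchy's theorem we may replace $\Gamma$ by $\Gamma_R$ in (2.2). On $\Gamma_R$ we have $\operatorname{Re}\lambda\ge\gamma|\lambda|\ge\gamma R$. The quantity $|e^{\tau\lambda^\rho}|e^{C_0|\lambda|^\rho}$ is at most $e^{-|\lambda|^\rho}$ on the two rays, and at most $e^{CR^\rho}$ on the arc. With $T=t+|s|^{1-\beta}$, Lemma 2.1 gives

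$$|g|+|g_s|+|g_t|\le C\exp\Big(\frac{|s|^{1+\beta}}{1+\beta}+C|s|-cRT+CR^\rho\Big).$$

Take $R$ to be a small multiple of $T^{1/(\rho-1)}$. Then $-cRT+CR^\rho\le-c_1T^\alpha$, and $T^\alpha\ge t^\alpha+|s|^{1+\beta}$. ∎

Choose $\kappa\in(0,1)$ with $\kappa>1-c_1(1+\beta)$. For a constant $M\ge2$, put

$$\Phi(s)=\frac{\kappa}{1+\beta}\langle s\rangle^{1+\beta},\qquad V=W+M-(\Phi')^2-\Phi'' .$$

We have $|\Phi'|\le\kappa\langle s\rangle^\beta$ and $0\le\Phi''\le1$. Therefore

$$(1-\kappa^2)W+M-1\le V\le W+M. \tag{2.3}$$

**Theorem 2.3.** *The function $v=e^{-Mt-\Phi(s)}g(t,s)$ satisfies*

$$v_t=v_{ss}+2\Phi'v_s-Vv, \tag{2.4}$$

$$|v|+|v_s|+|v_t|\le C\exp(-c|s|^{1+\beta}-ct^\alpha). \tag{2.5}$$

*Moreover, for all large $T$,*

$$\sup_{t\ge T}\|v(t)\|_{L^2(-1,1)}\ge\exp(-CT^\alpha). \tag{2.6}$$

*Proof.* Equation (2.4) follows from $g_t=g_{ss}-Wg$. Estimate (2.5) follows from Lemma 2.2 and the choice of $\kappa$.

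Denote the left-hand side of (2.6) by $\mathcal N(T)$. We use the inequality $|v(t,0)|^2\le C\|v(t)\|_{L^2(-1,1)}\|v(t)\|_{H^1(-1,1)}$. Together with (2.5) it gives

$$|g(t,0)|\le C\,\mathcal N(T)^{1/2}e^{-ct^\alpha},\qquad t\ge T.$$

Let $\sigma\ge1$ and $\gamma R>\sigma$. By Fubini's theorem and the residue theorem,

$$\int_0^\infty e^{\sigma t}g(t,0)\,dt=\frac1{2\pi i}\int_{\Gamma_R}\frac{e^{\tau\lambda^\rho}}{\lambda-\sigma}\,d\lambda=e^{\tau\sigma^\rho}+\frac1{2\pi i}\int_{\Gamma}\frac{e^{\tau\lambda^\rho}}{\lambda-\sigma}\,d\lambda .$$

The last integral is bounded uniformly in $\sigma\geq 1$. We split the first integral at $t=T$ and use $\int_0^\infty e^{\sigma t-ct^\alpha}dt\le Ce^{C\sigma^\rho}$. This yields

$$e^{\tau\sigma^\rho}\le Ce^{\sigma T}+C\,\mathcal N(T)^{1/2}e^{C\sigma^\rho}.$$

Choose $\sigma$ by $\tau\sigma^{\rho-1}=2T$. For large $T$ the first term on the right is less than half of the left-hand side. Since $\sigma^\rho$ is a constant multiple of $T^\alpha$, we obtain (2.6). ∎

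## 3. The case of thin tubes

Let $d\ge3$ and $\alpha>d/(d-2)$. Define $\beta$ by (2.1). The condition on $\alpha$ is equivalent to

$$\frac1{d-1}<\beta<1 .$$

Our tube will have width $r(s)=\langle s\rangle^{-\beta}$ and cross-sectional area proportional to $w(s)=r(s)^{d-1}$. The lower bound on $\beta$ says precisely that its volume is finite. Its cross-section is modeled on

$$Y=(-1,1)\times\mathbb T^{d-2},\qquad y=(x,\theta_1,\dots,\theta_{d-2}).$$

We begin with the transversal profile.

**Lemma 3.1.** *There are a real function $\psi\in C^\infty(\overline Y)$, not identically zero and vanishing on $\partial Y$, and bounded, real, piecewise continuous matrix fields $S,S_1$ on $Y$, with $S$ elliptic, such that*

$$\operatorname{div}(S\nabla\psi)=-\psi,\qquad\operatorname{div}(S_1\nabla\psi)=x\,\partial_x\psi \tag{3.1}$$

*in the sense of distributions. The set $\{\nabla\psi=0\}$ is the union of a closed null set and an open set on which $\psi=0$. If $d\ge4$, then $\psi$ can be chosen with compact support in $Y$.*

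*Proof.* If compact support is not required, take $\psi=\cos(\pi x/2)$ and $S=4\pi^{-2}I$. Let $S_1$ be the identity times the bounded function $\psi'(x)^{-1}\int_0^xz\psi'(z)\,dz$.

Now let $d\ge4$. For a large integer $N$ and $j\ge0$, put

$$m_j=(N+j)^4,\qquad\ell_j=(N+j)^{-2},\qquad x_0=\tfrac12,\qquad x_{j+1}=x_j+\ell_j .$$

Then $x_j\uparrow x_\infty<1$. Let $f_j=\cos(m_j\theta_1)$ for even $j$, and $f_j=\cos(m_j\theta_2)$ for odd $j$. The function $\psi$ will be even in $x$.

Fix a smooth odd function $\zeta$ with $\zeta=1$ on $[1/4,\infty)$. For $|x|\le1/2$ put

$$h(x)=m_0\int_0^x\zeta,\qquad\psi=e^{-h}f_0,\qquad\mu=m_0(1+\sup|\zeta'|),$$

$$S=\mu^{-1}\operatorname{diag}\Big(1,\frac{(h')^2-h''+\mu}{m_0^2},1,\dots,1\Big),\qquad S_1=\operatorname{diag}\Big(0,\frac{xh'}{m_0^2},0,\dots,0\Big).$$

Here $S$ is elliptic and (3.1) holds.

Fix a smooth function $\chi_*:[0,1]\to[0,1]$ which equals $0$ near $0$, equals $1$ near $1$, and is strictly increasing in between. On $[x_j,x_{j+1}]$ put $\chi(x)=\chi_*((x-x_j)/\ell_j)$, and continue $h$ and $\psi$ by

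$$h'=(1-\chi)m_j+\chi m_{j+1},\qquad\psi=e^{-h}\big((1-\chi)f_j+\chi f_{j+1}\big).$$

For $x\ge x_\infty$ put $\psi=0$, $S=\mu^{-1}I$ and $S_1=0$. Since $h(x_j)\ge\sum_{i<j}(N+i)^2$, the function $\psi$ is smooth. For fixed $|x|<x_\infty$, its gradient vanishes only on a null set of $\theta$. This proves the assertion on $\{\nabla\psi=0\}$.

It remains to define $S$ and $S_1$ on the layers $[x_j,x_{j+1}]\times\mathbb T^{d-2}$. On such a layer, uniformly in $j$,

$$\frac{h'}{m_j}=1+O(N^{-1}),\qquad\frac{m_{j+1}}{m_j}=1+O(N^{-1}),\qquad\frac{|\chi'|}{m_j}+\frac{|\chi''|+|h''|+\mu}{m_j^2}=O(N^{-2}). \tag{3.2}$$

Suppose that $p(x),q(x)$ are continuous and $|p|,|q|\le\delta m_j^2e^{-h}$. The vector field

$$G=-m_j^{-2}p\,\nabla f_j-m_{j+1}^{-2}q\,\nabla f_{j+1}$$

has no $x$-component, and $\operatorname{div}G=pf_j+qf_{j+1}$. We claim that $G=E\nabla\psi$ for a piecewise continuous matrix field $E$ with operator norm at most $6\delta$. There are two cases.

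*Case $1/4<\chi<3/4$.* The vectors $\nabla f_j$ and $\nabla f_{j+1}$ point along different coordinate axes. We take $E$ diagonal, with entries $-pe^h/((1-\chi)m_j^2)$ and $-qe^h/(\chi m_{j+1}^2)$ on these two axes and zero elsewhere.

*Case $\chi\le1/4$ or $\chi\ge3/4$.* By (3.2), both $|\nabla(e^{-h}f_j)|$ and $|\nabla(e^{-h}f_{j+1})|$ equal $(1+O(N^{-1}))m_je^{-h}$, and the contribution of $\chi'$ to $\nabla\psi$ is $O(N^{-2})m_je^{-h}$. Hence $|\nabla\psi|\ge m_je^{-h}/3$. Since $|G|\le2\delta m_je^{-h}$, we can take $E=G\otimes\nabla\psi/|\nabla\psi|^2$.

By (3.2), the function $-(\Delta\psi+\mu\psi)$ has the form $pf_j+qf_{j+1}$ with $\delta=O(N^{-1})$. We set $S=\mu^{-1}(I+E)$ with the corresponding $E$. This is elliptic for large $N$. The function $x\partial_x\psi$ has the same form with $\delta=O(1)$, and we take the corresponding $E$ as $S_1$. The layers with $x<0$ are treated in the same way.

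Finally, the $x$-components of $S\nabla\psi$ and $S_1\nabla\psi$ are $\mu^{-1}\partial_x\psi$ and $0$ throughout $Y$. So no singular terms arise between the layers, and (3.1) holds in $Y$. ∎

Next we coil the tube. We use the existence of badly approximable vectors [18, Chapter II]: for each $l\ge1$ there are $a\in\mathbb R^l$ and $c>0$ such that

$$\operatorname{dist}(ka,\mathbb Z^l)\ge c|k|^{-1/l}\qquad\text{for all integers }k\ne0. \tag{3.3}$$

**Lemma 3.2.** *For every ball in $\mathbb R^d$ there is a diffeomorphism $\Psi$ of $\mathbb R\times Y$ onto an open subset $\mathcal T$ of that ball with the following properties. The function $|\det D\Psi|$ is a constant multiple of $w(s)$, and the pullback of the Euclidean metric is uniformly comparable to $ds^2+r(s)^2|dy|^2$.*

*Proof.* For $l\ge2$ there is a smooth embedding $J_l$ of $[-1,1]\times\mathbb T^{l-1}$ into any given ball of $\mathbb R^l$, with constant Jacobian. To see this, embed $\mathbb T^{l-1}$ as a hypersurface, and let $j(\xi,\theta)$ be the Jacobian of the tubular coordinates. Replace the normal coordinate $\xi$ by $\int_0^\xi j(\xi',\theta)\,d\xi'$, restrict it to a small interval, and rescale.

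Write $J_{d-1}(y)=(z_1,z')\in\mathbb R\times\mathbb R^{d-2}$, with image in the unit ball. Let $a\in\mathbb R^{d-2}$ satisfy (3.3). Put $\eta=\min\{\beta,(d-1)\beta-1\}>0$. Let $H(s)$ be a positive multiple of $\int_0^s\langle\xi\rangle^{-1-\eta}d\xi$ with $|H|\le1/2$. For small $\delta>0$ define

$$\Psi_0(s,y)=\big(H(s)+\delta r(s)z_1,\ \ sa+\delta r(s)z',\ \ s\big)\in(-1,1)\times\mathbb T^{d-2}\times\mathbb T .$$

In the frame $(\partial_s,r^{-1}\partial_y)$ the differential of $\Psi_0$ is bounded and block triangular, with diagonal blocks $1$ and $\delta DJ_{d-1}$. Thus $\Psi=J_d\circ\Psi_0$ has the required Jacobian and metric.

It remains to prove injectivity. Suppose that $\Psi_0(s,y)=\Psi_0(\tilde s,\tilde y)$ with $|s|\le|\tilde s|$. Then $\tilde s=s+2\pi k$ for an integer $k$. If $k=0$, then $y=\tilde y$. If $k\ne0$, the first two components give

$$|H(\tilde s)-H(s)|\le2\delta r(s),\qquad\operatorname{dist}(ka,\mathbb Z^{d-2})\le r(s).$$

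By (3.3), $|k|\ge c\,r(s)^{-(d-2)}$. Our choice of $\eta$ gives $\langle s\rangle^{-1-\eta}\ge r^{d-1}$ and $\langle s\rangle^{-\eta}\ge r$. Hence

$$|H(\tilde s)-H(s)|\ge c\min\{|k|,\langle s\rangle\}\langle s\rangle^{-1-\eta}\ge c\,r(s),$$

with $c$ independent of $\delta$. This is a contradiction for small $\delta$. ∎

We now put the equation of Section 2 into the tube. For later use we record that the gradient of the solution stays in a plane which does not depend on time.

**Theorem 3.3.** *There are a real, piecewise continuous, elliptic matrix field $A$ on $\mathcal T$, a piecewise continuous field $\Pi$ of two-dimensional subspaces of $\mathbb R^d$, and a real solution $u$ of (1.1) in $\mathcal T$, such that (1.3) holds and $\nabla u(t,\cdot)\in\Pi$ almost everywhere for every $t$.*

*If $d\ge4$, we can arrange that $u$, extended by zero, is a solution in every bounded open set $\Omega\supset\overline{\mathcal T}$, with $A=I$ outside $\mathcal T$.*

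*Proof.* Let $\Phi,V,v$ be as in Theorem 2.3, and let $\psi,S,S_1$ be as in Lemma 3.1. Put

$$B=2\Phi'-\frac{w'}w,\qquad\varepsilon=\frac{(wB)'}{wV}.$$

We have $|B|\le C/r$. The function $(wB)'/w$ is bounded and does not depend on $M$. By (2.3), we can therefore fix $M$ so large that $S+\varepsilon(s)S_1$ is elliptic uniformly in $s$.

Let $e_x$ be the unit vector in the $x$-direction. On $\mathbb R\times Y$ define

$$\mathbb A=\begin{pmatrix}1&-Bx\,e_x^T\\ Bx\,e_x&V(S+\varepsilon S_1)\end{pmatrix}.$$

The off-diagonal blocks cancel in the quadratic form. Moreover $rB$ is bounded, and $r^2V$ is bounded above and below by positive constants. By Lemma 3.2, the field

$$A=(D\Psi\,\mathbb A\,D\Psi^T)\circ\Psi^{-1}$$

is elliptic on $\mathcal T$. In the coordinates $(s,y)$, the operator $\operatorname{div}(A\nabla\cdot)$ becomes $w^{-1}\operatorname{div}(w\mathbb A\nabla\cdot)$.

Let $U=v(t,s)\psi(y)$. Then

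$$\mathbb A\nabla U=\big(v_s\psi-Bv\,x\partial_x\psi,\ \ Bv_s\,x\psi\,e_x+Vv(S+\varepsilon S_1)\nabla\psi\big).$$

By (3.1) and (2.4),

$$\begin{aligned}w^{-1}\operatorname{div}(w\mathbb A\nabla U)={}&\Big(v_{ss}+\frac{w'}wv_s\Big)\psi-\varepsilon Vv\,x\partial_x\psi-Bv_s\,x\partial_x\psi\\&+Bv_s(\psi+x\partial_x\psi)+Vv(-\psi+\varepsilon x\partial_x\psi)\\={}&(v_{ss}+2\Phi'v_s-Vv)\psi=U_t .\end{aligned}\tag{3.4}$$

Put $u=U\circ\Psi^{-1}$. By (2.5), and since $\psi$ vanishes on $\partial Y$, we have $u\in C([0,\infty);H^1_0(\mathcal T))\cap C^1([0,\infty);L^2(\mathcal T))$. Hence (3.4) shows that $u$ is a solution.

The norm $\|u(t)\|^2$ is a constant multiple of $\int v(t,s)^2w(s)\,ds$. The upper bound in (1.3) follows from (2.5). The lower bound follows from (2.6), because $\|u(t)\|$ is nonincreasing.

Regard $s$, $x$ and $\psi$ as functions on $\mathcal T$. Let $\Pi$ be spanned by $\nabla s$ and $\nabla\psi$ where $\nabla\psi\ne0$, and by $\nabla s$ and $\nabla x$ elsewhere. By Lemma 3.1 this field is piecewise continuous. It contains $\nabla u=v_s\psi\nabla s+v\nabla\psi$.

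Finally let $d\ge4$, and take $\psi$ with compact support. For $\phi\in C^\infty(\mathbb R^d)$, the function $\phi\circ\Psi$ and its gradient are bounded. We multiply (3.4) by $w\,\phi\circ\Psi$ and integrate by parts. There are no boundary terms, because $\mathbb A\nabla U$ vanishes near $\mathbb R\times\partial Y$ and decays rapidly in $s$. Thus the weak form of the equation holds for all smooth test functions, and the last assertion follows. ∎

## 4. The case of incompressible flows

The solution of Theorem 3.3 depends on $A$ only through its action on the planes $\Pi$. We shall find a volume preserving change of variables after which the quadratic form of $A$ on these planes is a fixed multiple of the Euclidean one.

Let $A$ and $\Pi$ be as in Theorem 3.3. Fix $\nu>0$ strictly smaller than the ellipticity constant of $A$. Let $\mathcal B$ be a closed ball in $\mathcal T$ on which $A$ and $\Pi$ are continuous. Choose on $\mathcal B$ a continuous field $P$ of $2\times d$ matrices whose rows are an orthonormal basis of $\Pi$, and put

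$$G=\frac1{2\nu}P(A+A^T)P^T .$$

Then $I<G\le\Lambda I$, where $\Lambda$ does not depend on $\mathcal B$. For a Lipschitz map $X:\mathcal B\to\mathcal B$ define

$$N_X=G(X)-P(X)\,DX\,DX^TP(X)^T,\qquad\mathcal D(X)=\int_{\mathcal B}\operatorname{tr}N_X .$$

We call $X$ *admissible* if it is a smooth diffeomorphism of $\mathcal B$, equals the identity near $\partial\mathcal B$, has $\det DX=1$, and satisfies

$$N_X>0,\qquad\big|(I-P(X)^TP(X))DX\big|^2<d \tag{4.1}$$

at every point. Here $|\cdot|$ is the Hilbert–Schmidt norm.

The identity map is admissible. Every admissible map satisfies $|DX|^2\le2\Lambda+d$. Since $\det DX=1$, admissible maps are bi-Lipschitz with a constant depending only on $\Lambda$ and $d$.

**Lemma 4.1.** *There is $c>0$ such that every admissible $X$ is a uniform limit of admissible maps $X'$ with*

$$\mathcal D(X')\le\mathcal D(X)-c\,\mathcal D(X)^2/|\mathcal B| .$$

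*Proof.* Fix an interior point $z_0$ of $\mathcal B$. Write $M=DX(z_0)$, $P=P(X(z_0))$ and $N=N_X(z_0)$. Let $e,e'$ be orthonormal eigenvectors of $N$, where $e$ belongs to the larger eigenvalue $\Delta$. Thus $\operatorname{tr}N/2\le\Delta\le\Lambda$.

Put $a=M^{-1}P^Te$. Since $d\ge3$, there is a unit vector $n$ orthogonal to both $a$ and $M^TP^Te'$. Then $PMn=\sigma e$ for a number $\sigma$ with $|\sigma|\le\sqrt\Lambda$. The matrices

$$M_\tau=M(I+\tau a\otimes n)=M+\tau P^Te\otimes n$$

satisfy

$$(I-P^TP)M_\tau=(I-P^TP)M,\qquad PM_\tau M_\tau^TP^T=PMM^TP^T+(2\sigma\tau+\tau^2)\,e\otimes e. \tag{4.2}$$

Hence $M_\tau$ satisfies the strict inequalities (4.1) at $z_0$ for all $|\tau|\le\tau_0:=c_2\Delta$, where $c_2>0$ depends only on $\Lambda$.

Let $\mathcal B'$ be a small ball centered at $z_0$. Choose a smooth $\chi$ with compact support in its interior, such that $0\le\chi\le1$ and $\int\chi^2\ge|\mathcal B'|/2$. For large $k$ put

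$$H=-k^{-2}\tau_0\chi(z)\cos(kn\cdot z),\qquad\Theta=(\partial_nH)\,a-(\partial_aH)\,n .$$

The vector field $\Theta$ is divergence free. Because $a\perp n$, we have

$$\Theta=O(k^{-1}),\qquad n\cdot\Theta=O(k^{-2}),\qquad D\Theta=\tau(z)\,a\otimes n+O(k^{-1}),$$

where $\tau(z)=\tau_0\chi(z)\cos(kn\cdot z)$. Along an integral curve of $\Theta$, the function $\tau$ changes by $O(k^{-1})$ in unit time. Also $(a\otimes n)^2=0$. So the time-one map $Z$ of $\Theta$ preserves volume and satisfies

$$Z(z)=z+O(k^{-1}),\qquad DZ(z)=I+\tau(z)\,a\otimes n+O(k^{-1}).$$

On $\mathcal B'$, the differential of $X\circ Z$ is therefore as close to $M_{\tau(z)}$ as we wish, provided that $\mathcal B'$ is small enough and then $k$ is large enough. In particular $X\circ Z$ is admissible. As $k\to\infty$,

$$\int_{\mathcal B'}(2\sigma\tau+\tau^2)\longrightarrow\frac{\tau_0^2}2\int\chi^2\ge\frac{\tau_0^2}4|\mathcal B'| .$$

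By (4.2), passing from $X$ to $X\circ Z$ lowers $\mathcal D$ by at least $\tau_0^2|\mathcal B'|/5\ge c(\operatorname{tr}N)^2|\mathcal B'|$.

This holds for all sufficiently small balls centered at $z_0$. By Vitali's theorem and the continuity of $N_X$, there are finitely many disjoint such balls for which the sum of the numbers $(\operatorname{tr}N)^2|\mathcal B'|$ is at least $\frac12\int_{\mathcal B}(\operatorname{tr}N_X)^2$. We modify $X$ in all of them and apply the Cauchy–Schwarz inequality. ∎

**Lemma 4.2.** *There is a measure preserving bi-Lipschitz homeomorphism $X$ of $\mathbb R^d$, equal to the identity outside $\mathcal T$, such that for almost every $z\in\mathcal T$,*

$$A(X(z))\xi\cdot\xi=\nu\,|DX(z)^T\xi|^2\qquad\text{for all }\xi\in\Pi(X(z)). \tag{4.3}$$

*Proof.* First consider one ball $\mathcal B$ as above. Let $\mathcal X$ be the closure of the set of admissible maps in the uniform norm. It is a nonempty complete metric space. Its elements are measure preserving homeomorphisms of $\mathcal B$ which fix $\partial\mathcal B$ pointwise and have a common bi-Lipschitz constant.

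The map $X\mapsto DX$ from $\mathcal X$ to $L^2$ is a pointwise limit of continuous maps, as one sees by mollifying. By Baire's theorem it has a point of continuity $X$.

Choose admissible maps $X_j\to X$. Let $X_j'$ be given by Lemma 4.1, with $X_j'\to X$ as well. The differentials of both sequences converge to $DX$ in $L^2$. Hence $N_X\ge0$ almost everywhere, and $\mathcal D(X)\le\mathcal D(X)-c\,\mathcal D(X)^2/|\mathcal B|$. Thus $\mathcal D(X)=0$ and $N_X=0$ almost everywhere. This is (4.3) in $\mathcal B$.

Since $A$ and $\Pi$ are piecewise continuous, countably many disjoint balls of this kind cover $\mathcal T$ up to a null set. Define $X$ in each of them as above, and as the identity elsewhere. The bi-Lipschitz constants are uniform and the boundaries of the balls are fixed. So the resulting map is bi-Lipschitz on $\mathbb R^d$. ∎

We can now prove the main result.

**Theorem 4.3.** *Let $d\ge3$ and $\alpha>d/(d-2)$. There are a bounded connected open set $\Omega\subset\mathbb R^d$, a bounded, measurable, real, skew-symmetric matrix field $K$, and a real solution $u$ of (1.2) with Dirichlet boundary condition, such that*

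$$\exp(-Ct^\alpha)\le\|u(t)\|\le\exp(-ct^\alpha)\qquad\text{for all large }t.$$

*If $d\ge4$, then $\Omega$ may be any nonempty bounded open set, and $K$ and all the functions $u(t)$ are supported in a fixed compact subset of $\Omega$. For $d\geq 4$ there is also such a solution, with mean zero, on the torus $\mathbb T^d$.*

*Proof.* If $d=3$, let $\Omega=\mathcal T$. If $d\ge4$, choose the tube with $\overline{\mathcal T}\subset\Omega$. Let $A,\Pi,u$ be as in Theorem 3.3 and $X$ as in Lemma 4.2. Put

$$\tilde u(t,z)=u(t/\nu,X(z)),\qquad\tilde A=\nu^{-1}DX^{-1}(A\circ X)DX^{-T},\qquad\tilde\Pi=DX^T(\Pi\circ X).$$

Composition with $X$ preserves $H^1_0(\Omega)$ and the $L^2$ norm. Hence $\tilde u$ solves (1.1) with the matrix $\tilde A$ and satisfies (1.3). In $\mathcal T$ its gradient lies in $\tilde\Pi$. By (4.3), $\tilde A\xi\cdot\xi=|\xi|^2$ for $\xi\in\tilde\Pi$.

Let $Q$ be the orthogonal projection onto $\tilde\Pi$, and let $E=\tilde A-I$. The last identity says that $QEQ$ is skew-symmetric. Define

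$$K=EQ-QE^T-QEQ\quad\text{in }\mathcal T,\qquad K=0\quad\text{outside }\mathcal T.$$

Then $K$ is bounded and skew-symmetric, and $KQ=EQ$ in $\mathcal T$. Outside $\mathcal T$ we have $\nabla\tilde u=0$ almost everywhere. Therefore $(I+K)\nabla\tilde u=\tilde A\nabla\tilde u$ almost everywhere, and $\tilde u$ solves (1.2).

For the torus, take for $\Omega$ a small ball in $\mathbb T^d$ and extend the compactly supported $K$ and $\tilde u$ by zero. The mean of $\tilde u$ is conserved and tends to zero, so it vanishes. ∎

**Theorem 4.4.** *Let $\Omega$ and $K$ be as in Theorem 4.3. The closed span of the root functions of $L_{I-K}=-\Delta+b\cdot\nabla$ has infinite codimension in $L^2(\Omega)$.*

*Proof.* This operator is the adjoint of $L_{I+K}$. If $\phi$ is one of its root functions, then $\langle u(t),\phi\rangle$ is an exponential times a polynomial in $t$. Since it decays superexponentially, it is zero. Thus every $u(t)$ is orthogonal to all root functions.

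The functions $u(t)$ span a subspace invariant under the semigroup. If it had finite dimension, $u$ would be a nonzero exponential polynomial in $t$. This contradicts the upper bound in (1.3). ∎

## 5. The case of general coefficients

In this section $\Omega\subset\mathbb R^d$ is any bounded open set, $d\ge1$, and $A$ is any elliptic matrix field, real or complex. Write $L=L_A$. By the Poincaré inequality, its numerical range lies in $\{\operatorname{Re}\lambda\ge c,\ |\arg\lambda|\le\vartheta\}$ for some $\vartheta<\pi/2$.

Suppose that $u(t)=e^{-tL}f$ decays superexponentially, with $\|f\|=1$. Then

$$F(\lambda)=\int_0^\infty e^{\lambda t}u(t)\,dt$$

is entire. For $\operatorname{Re}\lambda<0$ we have $F-\lambda L^{-1}F=L^{-1}f$. By analytic continuation, $(L-\lambda)F(\lambda)=f$ for all $\lambda$.

**Lemma 5.1.** $\|F(\lambda)\|\le C\exp(C|\lambda|^{d/2})$ *for all $\lambda\in\mathbb C$.*

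*Proof.* Let $R\ge1$. Let $P$ be the spectral projection of the Dirichlet Laplacian of $\Omega$ for the interval $[0,8R/\nu]$, where $\nu$ is the ellipticity constant. Comparison with a cube shows that its rank $n$ is at most $CR^{d/2}$.

We have $\operatorname{Re}\langle(L+8RP)\phi,\phi\rangle\ge8R\|\phi\|^2$. Hence $T(\lambda)=(L+8RP-\lambda)^{-1}$ is holomorphic near the disc $|\lambda+R|\le4R$, and its norm on the disc is at most $1/(5R)$. Moreover $F=Tf+8RTPF$.

Let $\mathcal M(\lambda)=I-8RPT(\lambda)P$, acting on the range of $P$, and let $D=\det\mathcal M$. Then $\|\mathcal M\|\le3$ and $\mathcal MPF=PTf$. By Cramer's rule,

$$|D|\le3^n,\qquad|D|\,\|F\|\le3^{n+1}$$

on the disc. At its center, $\mathcal M(-R)^{-1}=I+8RP(L+R)^{-1}P$ has norm at most $9$. So $|D(-R)|\ge9^{-n}$.

We have $\log^+\|F\|\le\log(3^{n+1}/|D|)$, and $\log|D|$ is subharmonic. Therefore the mean of $\log^+\|F\|$ over the circle $|\lambda+R|=4R$ is at most $C(n+1)$. The function $\log^+\|F\|$ is nonnegative and subharmonic, so the Poisson formula gives $\log^+\|F(\lambda)\|\le C(n+1)$ for $|\lambda|\le R$. ∎

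**Theorem 5.2.** *If a nonzero solution of (1.1) decays superexponentially, then $d\ge3$ and*

$$\|u(t)\|\le C\exp\big(-ct^{d/(d-2)}\big).$$

*For $d\ge 3$ the exponent $d/(d-2)$ cannot be increased, even for equation (1.2).*

*Proof.* Choose $\omega\in(\vartheta,\pi/2)$, and define $\Gamma$ and $\Gamma_R$ with this angle as in Section 2. On $\Gamma$ the function $F(\lambda)=(L-\lambda)^{-1}f$ is bounded. The Dunford formula for the semigroup and Cauchy's theorem give

$$u(t)=\frac1{2\pi i}\int_\Gamma e^{-\lambda t}F(\lambda)\,d\lambda=\frac1{2\pi i}\int_{\Gamma_R}e^{-\lambda t}F(\lambda)\,d\lambda .$$

By Lemma 5.1, for $t,R\ge1$,

$$\|u(t)\|\le C\exp\big(CR^{d/2}-Rt\cos\omega\big).$$

If $d\le2$, letting $R\to\infty$ shows that $u(t)=0$ for all large $t$. Since $u$ is analytic in $t>0$, it vanishes identically, which is a contradiction. If $d\ge3$, take $R$ to be a small multiple of $t^{2/(d-2)}$. The last assertion follows from Theorem 4.3. ∎

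The same lemma, combined with the classical argument of [1, 5], shows that the flows of Theorem 4.3 cannot have continuous stream matrices.

**Theorem 5.3.** *If $K$ is real, skew-symmetric and continuous on $\overline\Omega$, then no nonzero solution of (1.2) decays superexponentially.*

*Proof.* By Theorem 5.2 we may assume $d\ge3$. Given $\epsilon>0$, approximate $K$ uniformly within $\epsilon$ by a smooth skew-symmetric field. Integrating the smooth part by parts gives

$$|\operatorname{Im}\langle L\phi,\phi\rangle|\le2\epsilon\|\nabla\phi\|^2+C_\epsilon\|\phi\|^2,\qquad\operatorname{Re}\langle L\phi,\phi\rangle=\|\nabla\phi\|^2 .$$

Hence, for large $M$, the numerical range of $L+M$ lies in a sector of half-angle less than $\pi/d$. The entire function $F(\lambda-M)$ is then $O(|\lambda|^{-1})$ outside a sector of opening less than $2\pi/d$. By Lemma 5.1 and the Phragmén–Lindelöf theorem it is bounded. So it vanishes, which contradicts $(L-\lambda)F=f\neq0$. ∎

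**Remark 5.4.** Let $d\ge3$. By Theorems 4.3 and 5.2, the exponents $\alpha>1$ for which (1.3) can hold form a half-line with endpoint $d/(d-2)$. We have not decided whether the endpoint itself occurs.

**Remark 5.5.** For $d=3$ our domain is the coiled tube, which is not Lipschitz. The proof of Lemma 3.1 needs two angular variables to produce a compactly supported profile. We do not know whether superexponential decay is possible for (1.2) in a three-dimensional ball.
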